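\documentclass[a4paper,reqno]{amsart}
\usepackage{enumerate,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Spa{{\mathcal X}}
\newcommand\Str{{\mathcal Y}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cD{{\mathcal D}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\ep{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator\dv{div}

\begin{document}

\title[Modified wave operators with large final states]{Modified wave operators for a Schr\"odinger equation with subcritical long-range nonlinearity and large final states}
\author{Claude}
\date{Autonomous unpublished manuscript}

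\begin{abstract}
We construct solutions of
\[ i\partial_t u+\Delta u=\lambda|u|^\alpha u \]
in $\R^N$, $N\ge1$, $0<\alpha<\frac2N$, with a prescribed behavior as $t\to\infty$ and no restriction on the size of the final state. In the defocusing case, every Schwartz final state is attained if $\alpha>\frac8{5N+4}$. For every $\alpha$, a modified wave operator is defined on a dense set which contains Gaussians and compactly supported functions. In the focusing case, we treat all $\alpha$ and a class of non-vanishing Gevrey final states of index less than $\frac{4-N\alpha}{4-2N\alpha}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the final state problem for the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS0}
i\partial_tu+\Delta u=\lambda|u|^\alpha u
\end{equation}
on $\R^N$, where $\lambda=1$ (defocusing case) or $\lambda=-1$ (focusing case), and
\begin{equation}\label{alpha}
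0<\alpha<\frac2N,\qquad\text{that is,}\qquad \delta:=\frac{N\alpha}2\in(0,1).
\end{equation}
The Cauchy problem is globally well-posed in $L^2(\R^N)$ and in $\Sigma=H^1(\R^N)\cap L^2(\R^N,|x|^2dx)$, see~\cite{Tsu,Caz}.

A free solution $e^{it\Delta}u_+$ behaves for large $t$ like $t^{-\frac N2}e^{i\frac{|x|^2}{4t}}\omega(\frac xt)$, with $\omega(y)=(2i)^{-\frac N2}\widehat u_+(\frac y2)$. We call $\omega$ the final state. When $\alpha\le\frac2N$, nontrivial solutions of~\eqref{NLS0} do not behave in this way~\cite{Str,Bar}. The question is then whether, given $\omega$, some solution has this behavior after a correction of the phase. The map from $\omega$ to that solution is the modified wave operator.

If $\alpha=\frac2N$, the correction is $\lambda|\omega|^\alpha\log t$. Modified wave operators were constructed for small final states by Ozawa~\cite{Oza} ($N=1$) and by Ginibre and Ozawa~\cite{GO} ($N=2,3$). For large final states in the one-dimensional defocusing case see~\cite{LS,KM1}, and for recent work at this exponent see~\cite{SW2}. The asymptotic behavior for the initial value problem is studied in~\cite{HN,CN2}.

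If $\alpha<\frac2N$, the correction grows like a power of $t$. It involves more and more derivatives of $|\omega|^\alpha$ as $\alpha$ decreases, while the nonlinearity becomes less and less smooth. For Hartree equations, where the second difficulty is absent, the corresponding theory is due to Ginibre and Velo~\cite{GV}. For~\eqref{NLS0}, the closest results are very recent. Shen and Wu~\cite{SW1} constructed modified wave operators in the whole range~\eqref{alpha}, for all $N$ and both signs, for final states that are small and do not vanish. Kawamoto and Mizutani~\cite{KM2} treated large final states for the defocusing equation in dimension $N=1$. To our knowledge, when $N\ge2$ and $\alpha<\frac2N$, the problem was open both for large final states and for final states with zeros.

We address both questions here. We begin by defining the phase. On the set $\{\omega\ne0\}$, let $X_0=\log|\omega|$ and, recursively,
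\begin{equation}\label{rec}
\begin{gathered}
G_j=\lambda\Big[\exp\Big(\alpha\sum_{k=0}^{j-1}X_k\tau^k\Big)\Big]_{j-1}+\sum_{k=1}^{j-1}\nabla Y_k\cdot\nabla Y_{j-k},\\
Y_j=\frac{G_j}{1-j\delta},\qquad X_j=-\frac1{j\delta}\Big(\Delta Y_j+2\sum_{k=0}^{j-1}\nabla X_k\cdot\nabla Y_{j-k}\Big),
\end{gathered}
\end{equation}
where $[\,\cdot\,]_j$ denotes the coefficient of $\tau^j$. This defines $G_j$ for $1\le j\le\frac1\delta$, and $X_j,Y_j$ for $1\le j<\frac1\delta$. We set
\begin{equation}\label{Theta}
\Theta(t,y)=\sum_{1\le j\le1/\delta}G_j(y)\frac{t^{1-j\delta}}{1-j\delta},
\end{equation}
where the fraction stands for $\log t$ if $j\delta=1$, and
\begin{equation}\label{defz}
z(t,x)=t^{-\frac N2}\exp\Big(i\frac{|x|^2}{4t}-i\Theta\Big(t,\frac xt\Big)\Big)\,\omega\Big(\frac xt\Big),
\end{equation}
with $z=0$ where $\omega(\frac xt)=0$. We use the space
\[
\Spa=\{\omega\in C^\infty(\R^N);\ \la\cdot\ra^{N+1}D^\beta\omega\in L^\infty(\R^N)\text{ for all }\beta\},\qquad\la y\ra=(1+|y|^2)^{\frac12},
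\]
which contains the Schwartz class. We say that $\omega\in\Spa$ is \emph{flat} if
\begin{equation}\label{flat}
|D^\beta\omega|\le C_{\beta,\nu}|\omega|^{1-\nu}\quad\text{on }\R^N,\text{ for all }\beta\text{ and all }0<\nu<1.
\end{equation}

The function $z$ is the leading part of a sequence of explicit approximations $z_K$, which are determined by $\omega$ (see~\eqref{VK} and the lines after it). We say that $u$ \emph{has the complete expansion} associated with $\omega$ if, for every $M$ and all sufficiently large $K$, $\|u(t)-z_K(t)\|_{L^2}=O(t^{-M})$ as $t\to\infty$.

For the defocusing equation we prove the following.

\begin{thm}\label{T1}
Let $N\ge1$ and $\lambda=1$, assume~\eqref{alpha}, and let $\omega\in\Spa$. Suppose that at least one of the following conditions holds:
\begin{enumerate}[{\rm (a)}]
\item $\alpha>\frac8{5N+4}$;
\item $\omega$ is flat.
\end{enumerate}
Then there exist a solution $u\in C(\R,\Sigma)$ of~\eqref{NLS0} and $\gamma>0$ such that
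\begin{equation}\label{asy}
t^{N(\frac12-\frac1p)}\|u(t)-z(t)\|_{L^p}\le C_p\,t^{-\gamma},\qquad t\ge2,
\end{equation}
for every $p\in[2,\infty]$ such that $H^1(\R^N)\hookrightarrow L^p(\R^N)$. In case {\rm(b)}, exactly one $L^2$ solution of~\eqref{NLS0} has the complete expansion associated with $\omega$. This solution belongs to $C(\R,\Sigma)$ and satisfies~\eqref{asy}.
\end{thm}

With more regularity, the sign of $\lambda$ is irrelevant.

\begin{thm}\label{T2}
Let $N\ge1$ and $\lambda=\pm1$, assume~\eqref{alpha}, and let
\begin{equation}\label{sigma}
1\le\sigma<\sigma_\star:=\frac{4-N\alpha}{4-2N\alpha}=\frac{2-\delta}{2-2\delta}.
\end{equation}
Suppose that $\omega\in L^2(\R^N)$ is smooth and that, for some constant $C_\star$,
\begin{equation}\label{gev}
|D^\beta\omega|\le C_\star^{|\beta|}(\beta!)^\sigma|\omega|\quad\text{on }\R^N,\text{ for all }\beta.
\end{equation}
Then there exist a solution $u\in C(\R,L^2(\R^N))$ of~\eqref{NLS0} and $\gamma>0$ such that~\eqref{asy} holds with $p=2$. It is unique in the class described in Proposition~$\ref{P-gev}$.
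\end{thm}

\begin{rem}
We illustrate the scope of these results.
\begin{enumerate}[{\rm (i)}]
\item Neither theorem has a smallness assumption. In case (a), nothing is assumed about the zeros of $\omega$.

\item If $\alpha>\frac1N$, then $\Theta=\lambda|\omega|^\alpha\frac{t^{1-\delta}}{1-\delta}$. Case (a) also contains the nonlinearity $|u|u$ on the line, for which $\Theta=2|\omega|\sqrt t-2(|\omega|^2)''\log t$.

\item The functions $ce^{-|y|^2}$ and $c\la y\ra^{-n}$, with $c\in\C$ and $n\ge N+1$, are flat. So is the function equal to $c\exp(-\frac{\nu}{1-|y|^2})$ for $|y|<1$ and to $0$ elsewhere, where $\nu>0$. Finite sums of translates and dilates of the latter, with disjoint supports, are flat and dense in $L^2(\R^N)$.

\item Condition~\eqref{gev} is satisfied by $c\la y\ra^{-n}$, $n>\frac N2$. It is also satisfied by $e^{\varphi(y)-\la y\ra}$, for every complex-valued, compactly supported $\varphi$ in the Gevrey class of index $\sigma$. Since $\sigma_\star>1$, Theorem~\ref{T2} applies to a dense subset of $L^2(\R^N)$ which contains non-analytic functions.

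\item By~\eqref{asy}, $t^{N(\frac12-\frac1p)}\|u(t)\|_{L^p}\to\|\omega\|_{L^p}$. Thus these solutions decay at exactly the linear rate.
\end{enumerate}
\end{rem}

\begin{rem}
Several questions are not answered here. We do not know whether every Schwartz final state is attained when $\lambda=1$ and $\alpha\le\frac8{5N+4}$, and we prove no uniqueness under (a) alone. We have not tried to minimize the regularity of $\omega$ in Theorem~\ref{T1}, and we do not claim that our classes of final states contain those of~\cite{SW1,KM2}. If $\lambda=-1$, a formal linearization of~\eqref{NLS1} below at a spatially constant solution predicts that the frequency $k$ is amplified by $\exp(c|k|^{1/\sigma_\star})$. This suggests that $\sigma_\star$ is optimal, but we do not prove it.
\end{rem}

Our starting point is the method of Cazenave and Naumkin~\cite{CN1,CN2}, in the form that Cazenave and Han~\cite{CH} gave it for the dissipative equation with $\alpha<\frac2N$. The pseudo-conformal transformation
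\begin{equation}\label{pc}
u(t,x)=t^{-\frac N2}e^{i\frac{|x|^2}{4t}}\,\overline v\Big(\frac1t,\frac xt\Big)
\end{equation}
changes~\eqref{NLS0} into
\begin{equation}\label{NLS1}
i\partial_sv+\Delta v=\lambda g(s)|v|^\alpha v,\qquad g(s)=s^{\delta-2},
\end{equation}
and $g$ is not integrable at $s=0$. In those papers, a lower bound $|v|\gtrsim\la y\ra^{-n}$ makes the nonlinearity smooth, and each derivative is allowed to lose a small power of $s$. In~\cite{CH}, moreover, the factor $|v|^\alpha$ is retained in the estimates, so that its smallness offsets the singularity of $g$.

We apply these ideas to an approximate solution instead of the solution itself. We build it on a region, depending on $s$, where $|\omega|\gtrsim s^{J\theta}\la y\ra^{-N-1}$ and each derivative costs at most $s^{-\theta}$. Near the zeros of $\omega$, the smallness of $|\omega|^\alpha$ offsets part of this cost. We do not attempt to solve the equation on the remaining region, and we only estimate the potential energy that it carries. The solution is then compared with its approximation by a modulated energy, which needs one derivative and no lower bound.

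Modulated energies are familiar from semiclassical analysis, see Alazard and Carles~\cite{AC} and Chiron and Rousset~\cite{CR}. Energies in which the defocusing sign replaces smallness were used for the one-dimensional final state problem in~\cite{LS,KM1}; see also~\cite{KM2}. For Theorem~\ref{T2}, we let the order of the approximation grow as $s\to0$, so that the error is exponentially small. G\'erard~\cite{Ger} used such approximations for the semiclassical limit with analytic data, and Gevrey classes appear in long-range scattering in~\cite{GV}.

Section~\ref{sPre} contains the facts we need on the Cauchy problem, and the formal solution of~\eqref{NLS1}. The main estimates are proved in Section~\ref{sEst}. They are used in Section~\ref{sAsy} to construct solutions of~\eqref{NLS1}, and we return to~\eqref{NLS0} in Section~\ref{sPrf}.

\section{Preliminary}\label{sPre}

The pair $(q,r)=(\frac4\delta,\frac4{2-\alpha})$ is admissible, and $q>2$. For an interval $I$, let $\Str(I)=L^\infty(I,L^2)\cap L^q(I,L^r)$. Strichartz's estimates (see~\cite{Caz}) state that if $i\partial_sw+\Delta w=E_1+E_2$ on $I$ and $s_0\in\overline I$, then
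\begin{equation}\label{stri}
\|w\|_{\Str(I)}\le C\big(\|w(s_0)\|_{L^2}+\|E_1\|_{L^1(I,L^2)}+\|E_2\|_{L^{q'}(I,L^{r'})}\big),
\end{equation}
with $C$ independent of $I$. By H\"older's inequality,
\begin{equation}\label{hold}
\||w_1|^\alpha w_2\|_{L^{q'}(I,L^{r'})}\le|I|^{1-\frac2q}\|w_1\|_{L^\infty(I,L^2)}^\alpha\|w_2\|_{\Str(I)}.
\end{equation}
An $L^2$ solution is a solution which is continuous with values in $L^2$ and belongs to $\Str(I)$ for compact $I$. We write $\cN(v)=|v|^\alpha v$.

\begin{prop}\label{P-wp}
Given $s_0>0$ and $v_0\in L^2$, equation~\eqref{NLS1} has a unique $L^2$ solution on $(0,\infty)$ with $v(s_0)=v_0$. Its $L^2$ norm is constant, and $v(s)$ depends continuously on $v_0$ in $L^2$. If $v_0\in\Sigma$, then $v\in C((0,\infty),\Sigma)$ and
\begin{equation}\label{vir}
\frac d{ds}\|yv\|_{L^2}^2=4\Im\int\overline v\,y\cdot\nabla v.
\end{equation}
If $v_0\in\Sigma\cap H^2$, then $v\in L^\infty(I,H^2)\cap W^{1,\infty}(I,L^2)$ for every $I=(s_0,s_1)$, $s_1<\infty$.
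\end{prop}

\begin{proof}
All but the last assertion are classical for~\eqref{NLS0}, see~\cite{Tsu,Caz}, and they are transported by~\eqref{pc}. For the last one we use time differences, following Kato~\cite{Kato}. Let $\widetilde v$ solve~\eqref{NLS1} up to an error $E$. By~\eqref{stri}-\eqref{hold}, applied on finitely many short intervals,
\[
\|v-\widetilde v\|_{\Str(I)}\le C\big(\|v(s_0)-\widetilde v(s_0)\|_{L^2}+\|E\|_{L^1(I,L^2)}\big),
\]
where $C$ depends on $s_0$ and on upper bounds for $s_1$ and the $L^2$ norms of $v,\widetilde v$. Note that $H^1\hookrightarrow L^{2\alpha+2}$. The choice $\widetilde v\equiv v_0$ gives $\|v(s_0+\tau)-v_0\|_{L^2}\le C\tau$. The choice $\widetilde v=v(\cdot+\tau)$ then shows that $v$ is Lipschitz continuous with values in $L^2$. The bound on $\Delta v$ follows from the equation.
\end{proof}

We next solve~\eqref{NLS1} formally. From now on,
\[
W=\overline\omega,\qquad V_0(s,y)=W(y)e^{i\Theta(1/s,y)},\qquad\vartheta=s\partial_s,
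\]
so that $V_0$ corresponds to $z$ under~\eqref{pc}. On $\{W\ne0\}$, we separate real and imaginary parts by writing $\nabla W/W=b_1+ib_2$ and $\Delta W/W=c_1+ic_2$. If $V=W\exp(\xi+i\eta/s)$ with $\xi,\eta$ real-valued, then
\begin{equation}\label{res}
i\partial_sV+\Delta V-\lambda g\cN(V)=V\Big(\frac is(\vartheta\xi+\cF_1)-\frac1{s^2}(\vartheta\eta-\eta+\cF_2)\Big),
\end{equation}
where
\begin{align*}
\cF_1={}&\Delta\eta+2(b_1+\nabla\xi)\cdot\nabla\eta+s(c_2+2b_2\cdot\nabla\xi),\\
\cF_2={}&\nabla\eta\cdot\nabla\eta+2sb_2\cdot\nabla\eta+\lambda s^\delta|W|^\alpha e^{\alpha\xi}
-s^2(c_1+2b_1\cdot\nabla\xi+\Delta\xi+\nabla\xi\cdot\nabla\xi).
\end{align*}
In $\cF_1$ and $\cF_2$, we substitute $\xi=\sum_{n\ge1}\tau^n\xi_n$ and $\eta=\sum_{n\ge1}\tau^n\eta_n$, and we multiply the explicit factors $s$, $s^\delta$, $s^2$ by $\tau$, $\tau$, $\tau^2$, respectively. We denote by $\cF_{1,n}$ and $\cF_{2,n}$ the resulting coefficients of $\tau^n$.

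Let $\cA_{n,k}$ be the real vector space spanned by the functions
\begin{equation}\label{mono}
(s^\delta|W|^\alpha)^j\,s^{n-j}(\log s)^l\,\pi(y),\qquad0\le j\le n,\quad l\ge0,
\end{equation}
where $\pi$ is a product of real or imaginary parts of quotients $D^\beta W/W$ whose orders $|\beta|\ge1$ add up to $k$. Clearly
\begin{equation}\label{alg}
\cA_{n,k}\cA_{n',k'}\subset\cA_{n+n',k+k'},\qquad\vartheta\cA_{n,k}\subset\cA_{n,k},\qquad D^\beta\cA_{n,k}\subset\cA_{n,k+|\beta|}.
\end{equation}

\begin{lem}\label{L-form}
There exist $\xi_n\in\cA_{n,2n}$ and $\eta_n\in\cA_{n,2n-2}$, $n\ge1$, which are combinations of the functions~\eqref{mono} with coefficients independent of $W$, such that
\begin{equation}\label{hier}
\vartheta\xi_n=-\cF_{1,n},\qquad(\vartheta-1)\eta_n=-\cF_{2,n},\qquad\eta_1=\frac{\lambda s^\delta|W|^\alpha}{1-\delta}.
\end{equation}
Set $\xi^K=\sum_{n\le K}\xi_n$ and $\eta^K=\sum_{n\le K}\eta_n$. If $K\ge\frac1\delta$, then $\eta^K/s-\Theta(1/s)$ is a finite linear combination of terms $s^\mu(\log s)^l|W|^{j\alpha}\pi$, with $\mu>0$ and $\pi$ of order at most $2K$.
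\end{lem}

\begin{proof}
If $p$ is a polynomial and $k\in\{0,1\}$, then
\[
(\vartheta-k)\big(s^\mu p(\log s)\big)=s^\mu\big((\mu-k)p+p'\big)(\log s).
\]
The map $p\mapsto(\mu-k)p+p'$ is invertible if $\mu\ne k$. If $\mu=k$, we invert it by requiring $p(0)=0$. Now $\cF_{2,n}$ involves only the $\xi_j,\eta_j$ with $j<n$, and $\cF_{1,n}$ involves these and $\eta_n$. By~\eqref{alg} and induction, $\cF_{2,n}\in\cA_{n,2n-2}$ and $\cF_{1,n}\in\cA_{n,2n}$. So we may define $\eta_n$ and then $\xi_n$.

A term~\eqref{mono} of $\eta_n$ with $j<n$ has $n\ge2$, so its exponent of $s$ is at least $1+\delta$. The terms with $j=n$ are found by deleting from $\cF_1,\cF_2$ the terms with an explicit factor $s$ or $s^2$. Since $b_1=\nabla X_0$, comparison with~\eqref{rec} shows that, for $n\delta<1$, these parts of $\xi_n$ and $\eta_n$ are $s^{n\delta}X_n$ and $s^{n\delta}Y_n$. If $n\delta=1$, this part of $\eta_n$ is $-G_n\,s\log s$. If $n\delta>1$, its exponent exceeds $1$. The last assertion follows.
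\end{proof}

We define
\begin{equation}\label{VK}
V_K=W\exp\big(\min\{\xi^K,1\}+i\eta^K/s\big),\qquad K\ge1,
\end{equation}
with $V_K=0$ where $W=0$. The function $z_K$ of the introduction is the image of $V_K$ by~\eqref{pc}.

Lastly, we record some convexity inequalities. For $\rho,\rho_*\ge0$, set
\[
f(\rho)=\rho^{\frac\alpha2},\qquad F(\rho)=\frac2{\alpha+2}\rho^{1+\frac\alpha2},\qquad\Pi=F(\rho)-F(\rho_*)-f(\rho_*)(\rho-\rho_*)\ge0.
\]
Then, with $\rho_*>0$ in~\eqref{cv2},
\begin{gather}
\rho_*^{1-\frac\alpha2}|f(\rho)-f(\rho_*)|^2\le C\Pi,\label{cv1}\\
\rho_*|f(\rho)-f(\rho_*)-f'(\rho_*)(\rho-\rho_*)|\le C\Pi,\label{cv2}\\
\rho^{1+\frac\alpha2}\le C\big(\Pi+\rho_*^{1+\frac\alpha2}\big).\label{cv3}
\end{gather}
Indeed, by homogeneity we may take $\rho_*=1$. Then $\Pi$ is comparable to $(\rho-1)^2$ for $\rho\le2$ and to $\rho^{1+\frac\alpha2}$ for $\rho\ge2$, and $\alpha<2$.

\section{Estimates for~\eqref{NLS1}}\label{sEst}

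Except in Lemma~\ref{L-gev}, we suppose in this section that $\lambda=1$, $W\in\Spa$ and $0<s\le\frac12$. We fix $\theta$ and $\ep$ such that
\begin{equation}\label{par}
0<\theta<\theta_0:=\min\Big\{\frac12,\frac\delta{2-\alpha}\Big\},\qquad2\ep=\min\{1-2\theta,\ \delta-(2-\alpha)\theta\},
\end{equation}
and two integers $J\ge2$ and $K\ge5/\ep$. Constants may depend on $W,\theta,J,K$, but not on $s$, $y$ or the solution under consideration. We set $\ell=s^\theta$ and define positive functions $d,m,h$ by
\[
d^2=\sum_{1\le|\beta|\le J}\ell^{2|\beta|}|D^\beta W|^2+\ell^{2J}\la y\ra^{-2N-2},\qquad m^2=|W|^2+d^2,\qquad h=|W|+\ell.
\]
The function $m$ is a substitute for $|W|$ which does not vanish, and $h$ is a local length scale. We have
\begin{equation}\label{basic}
d\le C\ell,\qquad m\le Ch,\qquad m\le C\la y\ra^{-N-1},\qquad\ell\le h\le C,\qquad|\nabla h|\le C.
\end{equation}
Therefore $\kappa=s^\delta m^\alpha+s$ satisfies
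\begin{equation}\label{gain}
\kappa h^{-2}\le C(s^\delta\ell^{\alpha-2}+s\ell^{-2})\le Cs^{2\ep},
\end{equation}
and in particular
\begin{equation}\label{key}
h^{-2}+g^{\frac12}m^{\frac\alpha2}h^{-1}\le Cs^{\ep-1}.
\end{equation}

Given a positive function $\mu(s,y)$, we write $\phi\in S(\mu)$ if $\phi$ is smooth and $|\vartheta^jD^\beta\phi|\le C_{j,\beta}\,\mu h^{-|\beta|}$ for all $j,\beta$. We use the same notation on subsets of $(0,\frac12]\times\R^N$. By the Leibniz and chain rules, $S(\mu)S(\mu')\subset S(\mu\mu')$, and $S(1)$ is stable under composition with smooth functions. Also, $1/\phi\in S(1/\mu)$ if $\phi\in S(\mu)$ and $|\phi|\ge\mu/C$.

We consider the regions
\[
\cG=\{(s,y);\ 3d^2<m^2\},\qquad\cB=\{(s,y);\ 3d^2\ge m^2\},
\]
and denote by $\cG_s,\cB_s$ their sections at time $s$. Let $\chi\in C^\infty(\R,[0,1])$ equal $1$ on $(-\infty,\frac13]$ and $0$ on $[\frac12,\infty)$, and let $\zeta=\chi(d^2/m^2)$. Then $\zeta=1$ on $\cG$, and $|W|^2\ge m^2/2>0$ on the support of $\zeta$. Our approximate solution is
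\begin{equation}\label{defV}
V=Ae^{i\Phi},\qquad A=We^{\zeta\xi^K},\qquad\Phi=\zeta\eta^K/s.
\end{equation}
We also set
\begin{equation}\label{defR}
\begin{gathered}
U=2\nabla\Phi,\qquad\cD=\partial_s+U\cdot\nabla+\tfrac12\dv U,\qquad P=\zeta|A|^\alpha,\\
\Gamma=\partial_s\Phi+|\nabla\Phi|^2+gP,\qquad R=i\cD A+\Delta A-\Gamma A.
\end{gathered}
\end{equation}

\begin{lem}\label{L-sym}
We have
\begin{gather}
A\in S(m),\quad A-W\in S(s^\ep m),\quad P\in S(m^\alpha),\quad U\in S(s^{\ep-1}h),\label{s1}\\
\Gamma\in S(gm^\alpha+s^{\ep-1}),\qquad R\in S(gm^{\alpha+1}+s^{\ep-1}m).\label{s2}
\end{gather}
In addition,
\begin{equation}\label{s3}
|A|\ge m/C,\qquad R\in S(s^{\ep K-2}m),\qquad\Gamma\in S(s^{\ep-1})\qquad\text{on }\cG.
\end{equation}
\end{lem}

\begin{proof}
We first show that $W\in S(m)$. Let $|\beta|\ge1$. The definition of $m$ gives $|D^\beta W|\le Cm\ell^{-|\beta|}$; for $|\beta|>J$ one uses the last term of $d^2$. This suffices where $|W|\le\ell$. Where $|W|\ge\ell$, we have $h\le2m$, so that $|D^\beta W|\le C\le Cm/h\le Cmh^{-|\beta|}$. Since $\ell\le h$, it follows that $d^2,m^2\in S(m^2)$, hence $\zeta\in S(1)$.

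On the support of $\zeta$, we have $|D^\beta W/W|\le Ch^{-|\beta|}$. By~\eqref{alg}, every element of $\cA_{n,k}$ therefore belongs there to $S(|\log s|^L\kappa^nh^{-k})$ for some $L$. We use~\eqref{gain} to absorb the logarithms, and we recall that $\eta_1$ has none. This gives, on that set and for all $n\ge1$,
\begin{equation}\label{xin}
\xi_n\in S(s^{\ep n}),\qquad\eta_n\in S(\kappa s^{\ep(n-1)})\subset S(s^{\ep n}h^2).
\end{equation}
Properties~\eqref{s1} follow. The formula for $\eta_1$ and~\eqref{xin} also give $\Phi\in S(s^{\delta-1}m^\alpha+s^\ep)$. Together with $\nabla\Phi\in S(s^{\ep-1}h)$, this yields the estimate of $\Gamma$ in~\eqref{s2}. Since $\partial_sA=\partial_s(A-W)$, we deduce from~\eqref{s1} and~\eqref{key} that
\begin{equation}\label{DA}
i\cD A+\Delta A\in S(s^{\ep-1}m),
\end{equation}
and the estimate of $R$ in~\eqref{s2} follows.

On $\cG$, the lower bound of $|A|$ is clear, and $e^{i\Phi}R$ is the expression~\eqref{res} with $(\xi,\eta)=(\xi^K,\eta^K)$. Replace $e^{\alpha\xi^K}$ by $\sum_{j<K}(\alpha\xi^K)^j/j!$ in $\cF_2$; the error is in $S(s^{\ep K})$. By~\eqref{hier}, what remains of $\vartheta\xi^K+\cF_1$ and of $(\vartheta-1)\eta^K+\cF_2$ is a finite sum of elements of $\cA_{n,2n}$ or $\cA_{n,2n-2}$ with $n>K$. These belong to $S(s^{\ep K})$, so $R\in S(s^{\ep K-2}m)$ on $\cG$. Finally, $\Gamma=(i\cD A+\Delta A-R)/A$ on $\cG$, and we apply~\eqref{DA}.
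\end{proof}

The quality of the approximation is measured by
\begin{equation}\label{defZ}
Z(s)=s^{\ep K-4}+\int_{\cB_s}(gm^{\alpha+2}+m^2h^{-2})\,dy.
\end{equation}

\begin{lem}\label{L-bad}
We have $m\le Cs^\theta$ on $\cB$, and
\begin{equation}\label{Z1}
Z(s)\le C\big(s^\theta+s^{(3+\alpha)\theta-2+\delta}\big).
\end{equation}
If $W$ is flat, then $m\le Cs^{J\theta}$ on $\cB$, and
\begin{equation}\label{Z2}
\int_{\cB_s}m^2\le Cs^{J\theta},\qquad Z(s)\le C\big(s^{\ep K-4}+s^{J\theta-2}\big).
\end{equation}
\end{lem}

\begin{proof}
On $\cB$ we have $|W|\le m\le\sqrt3\,d\le C\ell$. Let $\phi$ be $\Re W$ or $\Im W$, and let $T_k(\phi)=\max\{-k,\min\{\phi,k\}\}$. Then
\[
\int_{\{|\phi|\le k\}}|\nabla\phi|^2=-\int T_k(\phi)\Delta\phi\le k\|\Delta\phi\|_{L^1}.
\]
Consequently,
\[
\int_{\cB_s}m^2\le3\ell^2\int_{\{|W|\le C\ell\}}|\nabla W|^2+C\ell^4\le C\ell^3.
\]
Since $h\ge\ell$ and $\ep K\ge5$, this proves~\eqref{Z1}. If $W$ is flat, then~\eqref{flat} with $\nu=1/J$ gives $m\le C\ell m^{1-\frac1J}+C\ell^J$ on $\cB$, hence $m\le C\ell^J$ there. As $m$ is bounded in $L^1$, \eqref{Z2} follows.
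\end{proof}

Given a solution $v$ of~\eqref{NLS1}, we set
\[
a=e^{-i\Phi}v,\qquad w=a-A,\qquad\rho=|a|^2,\qquad\rho_*=P^{\frac2\alpha},\qquad Q=g\,(f(\rho)-P).
\]
Note that $\rho_*\le Cm^2$ everywhere, and $\rho_*=|A|^2$ on $\cG$. With $\Pi$ as in Section~\ref{sPre}, we define the modulated energy
\begin{equation}\label{defH}
H(s)=\int\big(|\nabla w|^2+h^{-2}|w|^2+g\Pi\big)\,dy.
\end{equation}

\begin{prop}\label{P-H}
Let $0<s_0<\frac12$, and let $v$ be a solution of~\eqref{NLS1} with $v(s_0)\in\Sigma\cap H^2$. Then
\begin{equation}\label{Hineq}
H'(s)\le Cs^{\ep-1}H(s)+Cs^{-1}Z(s)
\end{equation}
for almost all $s\in(s_0,\frac12)$, where $C$ is independent of $s_0$ and $v$.
\end{prop}

\begin{proof}
By Proposition~\ref{P-wp}, $w$ is bounded in $H^2$ on $(s_0,\frac12)$, and $\partial_sw$ and $Qa$ are bounded in $L^2$. So $H$ is absolutely continuous and the calculations below are justified. Equation~\eqref{NLS1} reads $i\cD a+\Delta a=(Q+\Gamma)a$, so that
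\begin{gather}
\cD w=i\Delta w-iQa-i\Gamma w+iR,\label{eqw}\\
\partial_s\rho+\dv(\rho U)=-2\Im(\overline a\Delta a).\label{eqrho}
\end{gather}

\emph{Step 1.} We claim that
\begin{equation}\label{err}
\|Qm/h\|_{L^2}+\|w\nabla\Gamma\|_{L^2}+\|\nabla R\|_{L^2}+\|R/h\|_{L^2}\le Cs^{\ep-1}(H+Z)^{\frac12}.
\end{equation}
On $\cG$, \eqref{cv1} gives $m^{2-\alpha}|f(\rho)-P|^2\le C\Pi$. On $\cB$, Young's inequality and~\eqref{cv3} give
\begin{equation}\label{onB}
m^{2-\alpha}|f(\rho)-P|^2+m^\alpha|w|^2\le C(\rho^{1+\frac\alpha2}+m^{\alpha+2})\le C(\Pi+m^{\alpha+2}).
\end{equation}
Since $(Qm/h)^2=(gm^\alpha h^{-2})\,g\,m^{2-\alpha}|f(\rho)-P|^2$, the first term in~\eqref{err} is estimated by~\eqref{key}. For the other terms, we use~\eqref{s3} on $\cG$. There $|w\nabla\Gamma|\le Cs^{\ep-1}|w|/h$, and
\[
\int_{\cG_s}(|\nabla R|^2+|R/h|^2)\le Cs^{2\ep K-5}\le CZ.
\]
On $\cB$, \eqref{s2} and~\eqref{key} give
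\[
|w\nabla\Gamma|\le Cs^{\ep-1}\big(g^{\frac12}m^{\frac\alpha2}+h^{-1}\big)|w|,\qquad
|\nabla R|+|R/h|\le Cs^{\ep-1}\big(g^{\frac12}m^{\frac\alpha2}+h^{-1}\big)m.
\]
We conclude by~\eqref{onB} and~\eqref{defZ}.

\emph{Step 2.} We multiply~\eqref{eqw} by $-2\Delta\overline w$, take the real part and integrate by parts:
\begin{equation}\label{id1}
\begin{split}
\frac d{ds}\int|\nabla w|^2={}&2\int Q\Im(\overline a\Delta w)-2\Re\sum_{j,k}\int\partial_jU_k\,\partial_kw\,\partial_j\overline w\\
&-\Re\int w\,\nabla\dv U\cdot\nabla\overline w+2\Im\int(w\nabla\Gamma-\nabla R)\cdot\nabla\overline w.
\end{split}
\end{equation}
Multiplying instead by $2h^{-2}\overline w$, and using $\Im(\overline wa)=\Im(\overline wA)$, we get
\begin{equation}\label{id2}
\begin{split}
\frac d{ds}\int h^{-2}|w|^2={}&\int|w|^2(\partial_s+U\cdot\nabla)h^{-2}+2\int\nabla(h^{-2})\cdot\Im(\overline w\nabla w)\\
&+2\int h^{-2}\big(Q\Im(\overline wA)-\Im(\overline wR)\big).
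\end{split}
\end{equation}
We have $\partial_sh^{-2}\le0$. Moreover, by~\eqref{basic}, \eqref{key} and~\eqref{s1},
\begin{equation}\label{coef}
|\nabla U|+h|\nabla^2U|+h^2|U\cdot\nabla(h^{-2})|+h|\nabla(h^{-2})|\le Cs^{\ep-1}.
\end{equation}
Using also~\eqref{err}, we obtain
\begin{equation}\label{st2}
\frac d{ds}\int(|\nabla w|^2+h^{-2}|w|^2)\le2\int Q\Im(\overline a\Delta w)+Cs^{\ep-1}(H+Z).
\end{equation}

\emph{Step 3.} We have $\Pi=F(\rho)-P\rho+\frac\alpha2F(\rho_*)$. The last term equals $\frac\alpha{\alpha+2}P^{1+\frac2\alpha}$, and its derivative with respect to $P$ is $\rho_*$. Hence
\[
\partial_s\Pi=(f(\rho)-P)\partial_s\rho-(\rho-\rho_*)\partial_sP.
\]
Integration by parts gives
\begin{align*}
-\int f(\rho)\dv(\rho U)&=-\frac\alpha2\int F(\rho)\dv U,\\
\int P\dv(\rho U)&=-\int(\rho-\rho_*)U\cdot\nabla P+\frac\alpha2\int F(\rho_*)\dv U.
\end{align*}
Since $F(\rho)-F(\rho_*)=\Pi+P(\rho-\rho_*)$, it follows from~\eqref{eqrho} that
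\begin{equation}\label{st3}
\frac d{ds}\int g\Pi=-\int\Big(\frac{2-\delta}s+\frac\alpha2\dv U\Big)g\Pi-g\int(\rho-\rho_*)T-2\int Q\Im(\overline a\Delta a),
\end{equation}
where $T=\partial_sP+U\cdot\nabla P+\frac\alpha2P\dv U$. We now add~\eqref{st2} and~\eqref{st3}. The second derivatives of the solution cancel, because
\[
\Im(\overline a\Delta w)-\Im(\overline a\Delta a)=-\Im(\overline w\Delta A)-\Im(\overline A\Delta A).
\]
Furthermore $|Qw\Delta A|\le C|Qm/h|\,|w/h|$, and this is controlled by~\eqref{err}. As $2-\delta>1$, we arrive at
\begin{equation}\label{st3b}
H'\le Cs^{\ep-1}(H+Z)-\frac gs\int\Pi+g\int|\Lambda|,
\end{equation}
where
\[
\Lambda=(\rho-\rho_*)T+2(f(\rho)-P)\Im(\overline A\Delta A).
\]

\emph{Step 4.} On $\cG$ we have $P=f(\rho_*)$ and $\rho_*=|A|^2$, so the definition of $R$ gives
\[
T=f'(\rho_*)\big(\partial_s\rho_*+\dv(\rho_*U)\big)=2f'(\rho_*)\big(\Im(\overline AR)-\Im(\overline A\Delta A)\big).
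\]
Thus, on $\cG$,
\[
\Lambda=2\big(f(\rho)-f(\rho_*)-f'(\rho_*)(\rho-\rho_*)\big)\Im(\overline A\Delta A)+2f'(\rho_*)(\rho-\rho_*)\Im(\overline AR).
\]
By~\eqref{cv2}, \eqref{s1} and~\eqref{s3}, $|\Lambda|\le Ch^{-2}\Pi+Cs^{\ep K-2}(|w|^2+m^2)$ there. Hence
\[
g\int_{\cG_s}|\Lambda|\le Cs^{\ep-1}H+Cs^{\ep K-4}(H+1)\le Cs^{\ep-1}(H+Z).
\]
On $\cB$ we only use $|T|\le Cm^\alpha/s$ and $|A\Delta A|\le Cm^2/s$. Young's inequality and~\eqref{cv3} yield
\[
|\Lambda|\le\frac Cs\big(\rho m^\alpha+\rho^{\frac\alpha2}m^2+m^{\alpha+2}\big)\le\frac1s\Pi+\frac Csm^{\alpha+2}.
\]
The first term on the right is absorbed by the negative term in~\eqref{st3b}, and~\eqref{Hineq} follows.
\end{proof}

For uniqueness we need a bound for the linearized flow. The real differential of $\cN$ is $\cN'(V)\psi=|V|^\alpha\psi+\alpha|V|^{\alpha-2}V\Re(\overline V\psi)$. We set
\[
B=(\alpha g)^{\frac12}\zeta|A|^{\frac\alpha2-1}A\in S(g^{\frac12}m^{\frac\alpha2}),\qquad
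\cL\psi=gP\psi+e^{i\Phi}B\,\Re\big(e^{-i\Phi}\overline B\psi\big),
\]
so that $\cL=g\cN'(V)$ on $\cG$. The coefficients of $\cL$ are bounded together with all their derivatives, locally uniformly in $s$. Therefore the equation
\begin{equation}\label{lin}
i\partial_s\psi+\Delta\psi=\cL\psi
\end{equation}
is well-posed in $H^k$ for every $k\in{\mathbb Z}$, in both time directions.

\begin{lem}\label{L-lin}
Suppose $m^\alpha\le Cs^{20}$ on $\cB$. Then the solutions of~\eqref{lin} satisfy $\|\psi(s)\|_{L^2}\le Cs^{-3}\|\psi(s')\|_{L^2}$ for $0<s\le s'\le\frac12$.
\end{lem}

\begin{proof}
Let $\psi$ be an $H^2$ solution. In this proof, we write $w=e^{-i\Phi}\psi$ and $\varphi=\Re(\overline Bw)$, and we consider
\[
H_0=\int(|\nabla w|^2+h^{-2}|w|^2+\varphi^2).
\]
We have $\cD w=i\Delta w-i\varphi B-i\Gamma w$. So~\eqref{id1} and~\eqref{id2} hold with $R=0$, with $Q$ replaced by $\varphi$, and with $a$ and $A$ replaced by $B$. Moreover, if $B_1=(\partial_s+U\cdot\nabla+i\Gamma)B$, then
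\[
\frac d{ds}\int\varphi^2=2\int\varphi\,\cD\varphi=2\int\varphi\Re(\overline{B_1}w)-2\int\varphi\Im(\overline B\Delta w).
\]
The terms containing $\Delta w$ cancel in $H_0'$.

By the assumption, \eqref{s2} and~\eqref{s3}, we have $\Gamma\in S(s^{\ep-1})$ everywhere, and $|B_1|\le C$ on $\cB$. On $\cG$,
\[
(\partial_s+U\cdot\nabla+i\Gamma)A=-\tfrac12(\dv U)A+i(\Delta A-R),\qquad|\Delta A-R|\le Ch^{-2}|A|,
\]
and so
\[
B_1=\Big(\frac{\delta-2}{2s}-\frac\alpha4\dv U+O(h^{-2})\Big)B.
\]
Note that $|B|/h\le Cs^{\ep-1}$ by~\eqref{key}, and that $|\partial_sh^{-2}|\le s^{-1}h^{-2}$. Using also~\eqref{coef}, we obtain
\[
|H_0'|\le\Big(\frac2s+Cs^{\ep-1}\Big)H_0.
\]
Thus each of $H_0(s)$ and $H_0(s')$ is at most $Cs^{-2}$ times the other. Since $|\nabla\Phi|+h^{-1}+|B|\le C/s$, each of $H_0(s)^{\frac12}$ and $\|\psi(s)\|_{H^1}$ is at most $C/s$ times the other. Hence the propagators from $s$ to $s'$ and from $s'$ to $s$ have norm at most $Cs^{-3}$ in $H^1$.

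The operator $\cL$ is symmetric for the real scalar product of $L^2$. So $\Im\int\psi_1\overline{\psi_2}$ is constant for any two solutions, and by duality the same bounds hold in $H^{-1}$. The result follows by interpolation.
\end{proof}

The last estimate of this section concerns the dependence on $K$ under the assumptions of Theorem~\ref{T2}. We may suppose $W\not\equiv0$. Since $|\nabla W|\le C|W|$, the function $W$ has no zeros and $|W|$ varies by a bounded factor on each unit ball. In particular, $W\in L^\infty$. By~\eqref{sigma}, $(1-\delta)(2\sigma-2)<\delta$ and $(1-\delta)(2\sigma-1)<1$. So we can fix $\nu$ and $\mu$ such that
\begin{equation}\label{nu}
\nu>1-\delta,\qquad0<\mu<1,\qquad\nu(2\sigma-2)<\mu\delta,\qquad\nu(2\sigma-1)<\mu.
\end{equation}

\begin{lem}\label{L-gev}
Under the assumptions of Theorem~$\ref{T2}$, there exist $s_1,\gamma_0>0$ with the following property. If $0<s\le s_1$ and $1\le n\le K\le s^{-\nu}$, then
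\begin{gather}
|\xi_n|+|\eta_n|\le2s^{\gamma_0n}\le2\cdot8^{-n},\label{g1}\\
|i\partial_sV_K+\Delta V_K-\lambda g\cN(V_K)|\le Cs^{-2}K^{4\sigma}4^{-K}|W|.\label{g2}
\end{gather}
\end{lem}

\begin{proof}
We fix $K$ and $y^0\in\R^N$; the constants below depend on neither. Let $\widetilde W$ be the Taylor polynomial of $W$ at $y^0$ of degree $2K+2$. For $|\beta|\le2K+2$ we have $(\beta!)^{\sigma-1}\le(4K)^{(\sigma-1)|\beta|}$. By~\eqref{gev}, there is therefore $\varrho=K^{1-\sigma}/C\le1$ such that $|\widetilde W/W(y^0)-1|\le\frac12$ on the complex polydisc of center $y^0$ and radius $2\varrho$.

For $n\le K$, the derivatives of $\xi_n,\eta_n$ of order at most $2$ at $y^0$ do not change if $W$ is replaced by $\widetilde W$. We make this replacement. If $\phi$ is holomorphic, the real part of its restriction to $\R^N$ has the holomorphic extension $\frac12(\phi(y)+\overline{\phi(\overline y)})$, and similarly for the imaginary part. We apply this to $\log(\widetilde W/W(y^0))$ and to $D^\beta\widetilde W/\widetilde W$. In this way, all functions~\eqref{mono} extend to the polydisc.

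On the polydisc of radius $\varrho$, we use Nagumo's norms
\[
\|\phi\|_k=\sup|\phi(y)|\big(\varrho-\max_j|y_j-y^0_j|\big)^k.
\]
They satisfy $\|\phi\psi\|_{k+k'}\le\|\phi\|_k\|\psi\|_{k'}$ and, by Cauchy's inequality, $\|\partial_j\phi\|_{k+1}\le e(k+1)\|\phi\|_k$. In addition, $\||\widetilde W|^\alpha\|_0\le C$, and each $\pi$ of order $k$ satisfies $\|\pi\|_k\le C_\pi$. We set
\[
\kappa_K(s)=s^{\mu\delta}+Ks^\mu,\qquad
x_n=\sup_{0<s\le1}\frac{\|\xi_n\|_{2n}}{\kappa_K^n},\qquad
e_n=n\sup_{0<s\le1}\frac{\|\eta_n\|_{2n-2}}{\kappa_K^n}.
\]
Fix an integer $n_0\ge\frac2{\mu\delta}$; note that $n_0\ge3$. By Lemma~\ref{L-form}, $x_n+e_n\le C$ for $n<n_0$. For $n\ge n_0$,
\[
\xi_n=-\int_0^s\cF_{1,n}\frac{ds'}{s'},\qquad\eta_n=-s\int_0^s\cF_{2,n}\frac{ds'}{s'^2}.
\]
Since $s^{-\mu\delta}\kappa_K$ is nondecreasing, both integral operators map $\kappa_K^n$ to a function bounded by $\frac Cn\kappa_K^n$. We also have $ns\le\kappa_K$ for $n\le K$. Hence, for $n_0\le n\le K$,
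\begin{align*}
x_n&\le C\Big(e_n+\sum_{i+j=n}x_ie_j+x_{n-1}\Big),\\
e_n&\le C\Big(\sum_{i+j=n}e_ie_j+e_{n-1}+\Big[\exp\Big(\alpha\sum_{j<n}x_j\tau^j\Big)\Big]_{n-1}+x_{n-2}+\sum_{i+j=n-2}x_ix_j\Big),
\end{align*}
where $i,j\ge1$. Let $\Upsilon_n=\sum_{1\le j\le n}(x_j+e_j)\tau^j$ with $0<\tau\le1$, and $\Upsilon_0=0$. We insert the second inequality in the first and sum. This gives
\[
\Upsilon_n\le C_1\big(\Upsilon_{n-1}^2+\tau e^{2\Upsilon_{n-1}}\big),\qquad1\le n\le K,
\]
for some $C_1\ge1$. For $\tau=\tau_0:=(4eC_1^2)^{-1}$, induction shows that $\Upsilon_n\le\frac1{2C_1}$. So $x_n+e_n\le\tau_0^{-n}$.

We evaluate at $y^0$ and set $p=\kappa_K/(\tau_0\varrho^2)$. We obtain
\[
|\xi_n|+|\eta_n|\le2p^n,\qquad|D^\beta\xi_n|+|D^\beta\eta_n|\le CK^{2\sigma}p^n\quad(|\beta|\le2).
\]
If $K\le s^{-\nu}$, then $p\le C(s^{\mu\delta-\nu(2\sigma-2)}+s^{\mu-\nu(2\sigma-1)})$. By~\eqref{nu}, $p\le s^{\gamma_0}\le\frac18$ for suitable $\gamma_0$ and $s\le s_1$. This proves~\eqref{g1}, and shows that the truncation in~\eqref{VK} is inactive.

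Finally, consider the functions of $\tau$ obtained from $\cF_1,\cF_2$ as in Section~\ref{sPre}, with the series stopped at $n=K$. They are entire, and bounded by $CK^{4\sigma}$ for $|\tau|\le4$. By~\eqref{hier}, $\vartheta\xi^K+\cF_1$ and $(\vartheta-1)\eta^K+\cF_2$ are the sums of their Taylor coefficients of order greater than $K$. These sums are at most $CK^{4\sigma}4^{-K}$, and~\eqref{g2} follows from~\eqref{res}.
\end{proof}

\section{Asymptotics for~\eqref{NLS1}}\label{sAsy}

We now construct solutions of~\eqref{NLS1} that behave like $V_0$ as $s\downarrow0$. The first two propositions use the notation~\eqref{par}--\eqref{defZ}.

\begin{prop}\label{P-ex}
Let $\lambda=1$ and $W\in\Spa$. Suppose that $\theta,J,K$ are such that $Z(s)\le Cs^{2M}$ for some $M>0$. Then~\eqref{NLS1} has a solution $v\in C((0,\infty),\Sigma)$ with
\begin{equation}\label{close}
\|e^{-i\Phi}(v-V)(s)\|_{H^1}\le Cs^M,\qquad0<s\le\tfrac12.
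\end{equation}
Moreover, there exists $\gamma>0$ such that $\|v(s)-V_0(s)\|_{L^p}\le C_ps^\gamma$ for $0<s\le\frac12$, whenever $p\ge2$ and $H^1\hookrightarrow L^p$.
\end{prop}

\begin{proof}
For $k\ge3$, let $v_k$ be the solution with $v_k(\frac1k)=V(\frac1k)\in\Sigma\cap H^2$. At $s=\frac1k$ we have $w=0$, $\Pi=0$ on $\cG$, and $\Pi\le Cm^{\alpha+2}$ on $\cB$. So $H(\frac1k)\le CZ(\frac1k)$. Since $s^{\ep-1}$ is integrable at $0$, Proposition~\ref{P-H} and Gronwall's lemma give $H(s)\le Cs^{2M}$ on $[\frac1k,\frac12]$, with $C$ independent of $k$. As $h$ is bounded, $v_k$ satisfies~\eqref{close} on this interval.

It follows from this and~\eqref{s1} that $\|\nabla v_k(s)\|_{L^2}\le Cs^{\ep-1}$. By~\eqref{vir}, $\frac d{ds}\|yv_k\|_{L^2}\le2\|\nabla v_k\|_{L^2}$. Hence $v_k(\frac12)$ is bounded in $\Sigma$, and a subsequence converges in $L^2$ to an element of $\Sigma$. Let $v$ be the solution with this value at $s=\frac12$. By continuous dependence, $v_k(s)\to v(s)$ in $L^2$ for every $s$, along the subsequence. Estimate~\eqref{close} follows by weak lower semicontinuity.

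It remains to compare $V$ with $V_0$. On $\cB$, we have $|V|+|V_0|\le Cm\le Cs^\theta$. On $\cG$, Lemma~\ref{L-form} gives $|\Phi-\Theta(1/s)|\le Cs^{\gamma_1}|W|^{-2K}$ for some $\gamma_1>0$. Since $|e^{ix}-1|\le2|x|^{\frac1{2K}}$, we get
\[
|V-V_0|\le|A-W|+2|W|\,|\Phi-\Theta(1/s)|^{\frac1{2K}}\le C\big(s^\ep+s^{\frac{\gamma_1}{2K}}\big)\quad\text{on }\cG.
\]
Thus $\|V-V_0\|_{L^\infty}$ is bounded by a positive power of $s$. Also, $V-V_0$ is bounded in $L^1$. The last assertion follows by interpolation, \eqref{close} and Sobolev's embedding.
\end{proof}

\begin{prop}\label{P-un}
Let $\lambda=1$ and let $W\in\Spa$ be flat. Exactly one $L^2$ solution $v$ of~\eqref{NLS1} satisfies $\|v(s)-V_K(s)\|_{L^2}=O(s^M)$ as $s\downarrow0$, for every $M$ and all sufficiently large $K$. This solution satisfies the conclusions of Proposition~$\ref{P-ex}$.
\end{prop}

\begin{proof}
Let $\theta=\theta_0/2$ and $M_0=20/\min\{\alpha,1\}$. Given $M\ge M_0$, choose $J$ and $K$ with $J\theta\ge2M+2$ and $\ep K\ge2M+4$. By Lemma~\ref{L-bad}, $Z\le Cs^{2M}$, so Proposition~\ref{P-ex} provides a solution $v^M$. Let $K'\ge K$. For small $s$, \eqref{xin} gives $|V-V_{K'}|\le Cs^{\ep K-1}m$ on $\cG$. On $\cB$, we have $|V-V_{K'}|\le Cm$. Hence, by~\eqref{Z2} and~\eqref{close},
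\begin{equation}\label{allK}
\|V-V_{K'}\|_{L^2}+\|v^M-V_{K'}\|_{L^2}=O(s^M)\qquad\text{for all }K'\ge K.
\end{equation}

From now on, $V$ is the approximation chosen for $M=M_0$. We claim that at most one $L^2$ solution satisfies $\|v-V\|_{L^2}=O(s^{M_0})$. By~\eqref{allK}, this condition holds for every $v^M$, and for every solution as in the statement. So the claim implies that all these solutions coincide, which proves the proposition.

Let $v_1,v_2$ satisfy this condition, and set $\phi=v_1-v_2$ and $\varpi=|v_1-V|+|v_2-V|$. Then $\|\varpi\|_{L^2}^\alpha\le Cs^{20}$, and $m^\alpha\le Cs^{20}$ on $\cB$. We write
\[
i\partial_s\phi+\Delta\phi=\cL\phi+E.
\]
Recall that $\cL=g\cN'(V)$ on $\cG$, while both are $O(gm^\alpha)$ on $\cB$. If $|x-V|\le\varpi$, then $|\cN'(x)-\cN'(V)|$ is at most $C\varpi^\alpha$ when $\alpha\le1$, and at most $C(\varpi+\varpi^\alpha)$ when $1<\alpha<2$. In the latter case, $\varpi\le s^{10}+s^{-10}\varpi^\alpha$. Thus in all cases
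\[
|E|\le Cg\,(s^{10}+s^{-10}\varpi^\alpha)|\phi|.
\]
Let $I=(\tau,2\tau)$ with $\tau$ small. By~\eqref{hold}, the norm of $E$ in $L^1(I,L^2)+L^{q'}(I,L^{r'})$ is at most $C\tau^8\|\phi\|_{\Str(I)}$. Since $|\cL\phi|\le Cg|\phi|$, it follows from~\eqref{stri} that
\[
\|\phi\|_{\Str(I)}\le C\tau^{-1}\|\phi\|_{L^\infty(I,L^2)}.
\]

Let $s_0$ be small, and let $\psi$ solve~\eqref{lin} with $\psi(s_0)$ a Schwartz function of norm $1$ in $L^2$. If $2\tau\le s_0$, Lemma~\ref{L-lin} and~\eqref{stri} give $\|\psi\|_{\Str(I)}\le C\tau^{-4}$. We have
\[
\frac d{ds}\Im\int\phi\overline\psi=-\Re\int E\overline\psi,\qquad\Big|\int\phi(s)\overline{\psi(s)}\Big|\le Cs^{M_0-3}.
\]
We integrate over $(0,s_0)$, split this interval dyadically, and take the supremum over $\psi(s_0)$. This yields
\[
\|\phi(s_0)\|_{L^2}\le Cs_0^3\sup_{0<s\le s_0}\|\phi(s)\|_{L^2}.
\]
Hence $\phi=0$ for small $s$, and then for all $s$ by Proposition~\ref{P-wp}.
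\end{proof}

We turn to the Gevrey case. With $\nu$ as in~\eqref{nu}, let $\tau_K=K^{-1/\nu}$ and $I_K=(\tau_{K+1},\tau_K]$.

\begin{prop}\label{P-gev}
Under the assumptions of Theorem~$\ref{T2}$, equation~\eqref{NLS1} has a unique $L^2$ solution such that
\[
\|v-V_K\|_{\Str(I_K)}=O(2^{-K})\quad\text{as }K\to\infty.
\]
Moreover, there exists $\gamma>0$ such that $\|v(s)-V_0(s)\|_{L^2}\le Cs^\gamma$ for $0<s\le\frac12$.
\end{prop}

\begin{proof}
Let $K_0$ be large. On $I_K$, $K\ge K_0$, we set $\widehat V=V_K$ and $\widehat R=i\partial_sV_K+\Delta V_K-\lambda g\cN(V_K)$. Let $D_K=V_{K-1}(\tau_K)-V_K(\tau_K)$ be the jump of $\widehat V$ at $\tau_K$. Lemma~\ref{L-gev} gives $|\widehat V|\le2|W|$ and
\begin{equation}\label{gerr}
\|\widehat R\|_{L^1(I_K,L^2)}+\|D_K\|_{L^2}\le C3^{-K}.
\end{equation}
We work in the space of functions on $(0,\tau_{K_0}]\times\R^N$ with norm $\sup_{K\ge K_0}2^K\|w\|_{\Str(I_K)}$. For $w$ in this space, $\widehat V+w$ is an $L^2$ solution if and only if
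\[
w(s)=-\sum_{\tau_j<s}e^{i(s-\tau_j)\Delta}D_j-i\int_0^se^{i(s-s')\Delta}\big(\lambda g\,(\cN(\widehat V+w)-\cN(\widehat V))-\widehat R\big)\,ds'.
\]
Denote the right-hand side by $\mathcal Tw$. By~\eqref{stri} and~\eqref{gerr}, the norm of $\mathcal T0$ tends to $0$ as $K_0\to\infty$. Let $w_1,w_2$ belong to the ball of radius $L$. We have
\[
|\cN(\widehat V+w_1)-\cN(\widehat V+w_2)|\le C(1+|w_1|^\alpha+|w_2|^\alpha)|w_1-w_2|.
\]
Therefore, by~\eqref{stri}-\eqref{hold},
\[
\|\mathcal Tw_1-\mathcal Tw_2\|_{\Str(I_K)}\le C\sum_{j\ge K}\Big(\int_{I_j}g+g(\tau_{j+1})(L2^{-j})^\alpha\Big)\|w_1-w_2\|_{\Str(I_j)}.
\]
The factor in parentheses tends to $0$ as $j\to\infty$. Indeed, $g(\tau_{j+1})$ grows polynomially, and
\[
(1-\delta)\int_{I_j}g=(j+1)^{\frac{1-\delta}\nu}-j^{\frac{1-\delta}\nu},\qquad\text{with }\nu>1-\delta.
\]
So, for every $L$, the map $\mathcal T$ is a contraction of the ball of radius $L$ when $K_0$ is large enough. Together with Proposition~\ref{P-wp}, this proves existence and uniqueness.

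Fix $K_1\ge\max\{\frac1\delta,\frac2{\gamma_0}\}$. For $s\in I_K$ with $K$ large, \eqref{g1} gives $|\xi^K|\le Cs^{\gamma_0}$ and $|\eta^K-\eta^{K_1}|\le Cs^2$. All quotients $D^\beta W/W$ are bounded. Hence, by Lemma~\ref{L-form}, $|\eta^{K_1}/s-\Theta(1/s)|$ is bounded by a positive power of $s$. Thus $|\widehat V-V_0|\le Cs^\gamma|W|$ for some $\gamma>0$, and the last assertion follows.
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}\label{sPrf}

Let $v$ be an $L^2$ solution of~\eqref{NLS1} and define $u$ by~\eqref{pc}. Then $u$ solves~\eqref{NLS0} for $t>0$ and extends to a global solution. It belongs to $C(\R,\Sigma)$ if $v(1)\in\Sigma$. Moreover,
\begin{equation}\label{transf}
t^{N(\frac12-\frac1p)}\|u(t)-z(t)\|_{L^p}=\|v(1/t)-V_0(1/t)\|_{L^p},
\end{equation}
and the same identity holds with $z_K$ and $V_K$.

Suppose that condition (a) of Theorem~\ref{T1} holds. The inequality $(3+\alpha)\frac\delta{2-\alpha}>2-\delta$ is equivalent to $5\delta+2\alpha>4$, which is exactly (a). The inequality $\frac{3+\alpha}2>2-\delta$ is equivalent to $\alpha>\frac1{N+1}$, which follows from (a). So we can choose $\theta<\theta_0$ with $(3+\alpha)\theta>2-\delta$. We take $J=2$ and any $K\ge5/\ep$. By~\eqref{Z1}, Proposition~\ref{P-ex} applies, and~\eqref{asy} follows from~\eqref{transf}.

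Under condition (b), the assertions of Theorem~\ref{T1} follow in the same way from Proposition~\ref{P-un}. Theorem~\ref{T2} follows from Proposition~\ref{P-gev} and~\eqref{transf}. \qed

\begin{thebibliography}{99}

\bibitem{AC} T. Alazard and R. Carles, Supercritical geometric optics for nonlinear Schr\"odinger equations, Arch. Ration. Mech. Anal. 194 (2009), 315--347.

\bibitem{Bar} J. E. Barab, Nonexistence of asymptotically free solutions for a nonlinear Schr\"odinger equation, J. Math. Phys. 25 (1984), 3270--3273.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics 10, Amer. Math. Soc., 2003.

\bibitem{CH} T. Cazenave and Z. Han, Asymptotic behavior for a Schr\"odinger equation with nonlinear subcritical dissipation, Discrete Contin. Dyn. Syst. 40 (2020), 4801--4819.

\bibitem{CN1} T. Cazenave and I. Naumkin, Local existence, global existence, and scattering for the nonlinear Schr\"odinger equation, Commun. Contemp. Math. 19 (2017), 1650038.

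\bibitem{CN2} T. Cazenave and I. Naumkin, Modified scattering for the critical nonlinear Schr\"odinger equation, J. Funct. Anal. 274 (2018), 402--432.

\bibitem{CR} D. Chiron and F. Rousset, Geometric optics and boundary layers for nonlinear Schr\"odinger equations, Comm. Math. Phys. 288 (2009), 503--546.

\bibitem{Ger} P. G\'erard, Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire, S\'eminaire sur les \'Equations aux D\'eriv\'ees Partielles 1992--1993, \'Ecole Polytechnique, Exp. XIII.

\bibitem{GO} J. Ginibre and T. Ozawa, Long range scattering for nonlinear Schr\"odinger and Hartree equations in space dimension $n\ge2$, Comm. Math. Phys. 151 (1993), 619--645.

\bibitem{GV} J. Ginibre and G. Velo, Long range scattering and modified wave operators for some Hartree type equations. I, Rev. Math. Phys. 12 (2000), 361--429; II, Ann. Henri Poincar\'e 1 (2000), 753--800; III, J. Differential Equations 175 (2001), 415--501.

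\bibitem{HN} N. Hayashi and P. I. Naumkin, Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations, Amer. J. Math. 120 (1998), 369--389.

\bibitem{Kato} T. Kato, On nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 46 (1987), 113--129.

\bibitem{KM1} M. Kawamoto and H. Mizutani, Modified wave operators for the defocusing cubic nonlinear Schr\"odinger equation in one space dimension with large scattering data, preprint, 2025.

\bibitem{KM2} M. Kawamoto and H. Mizutani, Large-data modified wave operators for the defocusing nonlinear Schr\"odinger equation in one space dimension with subcritical long-range nonlinearity, arXiv:2609.12518.

\bibitem{LS} H. Lindblad and A. Soffer, Scattering and small data completeness for the critical nonlinear Schr\"odinger equation, Nonlinearity 19 (2006), 345--353.

\bibitem{Oza} T. Ozawa, Long range scattering for nonlinear Schr\"odinger equations in one space dimension, Comm. Math. Phys. 139 (1991), 479--493.

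\bibitem{SW1} J. Shen and Y. Wu, Modified wave operators for nonlinear Schr\"odinger equations in the full subcritical long range regime, arXiv:2609.11095.

\bibitem{SW2} J. Shen and Y. Wu, Modified wave operators for the critical long-range nonlinear Schr\"odinger equation, arXiv:2611.31754.

\bibitem{Str} W. A. Strauss, Nonlinear scattering theory, in \emph{Scattering theory in mathematical physics}, Reidel, 1974, 53--78.

\bibitem{Tsu} Y. Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, Funkcial. Ekvac. 30 (1987), 115--125.

\end{thebibliography}

\end{document}
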